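# Exponential lower bounds for nondeterministic Boolean branching programs of linear length

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a Boolean function in P that requires size $2^{\Omega(n)}$ on nondeterministic branching programs of length $O(n)$. In particular, it requires exponential size on *semantic* nondeterministic read-once branching programs, for which no superpolynomial lower bound over the Boolean domain was known. Subexponential-size lower bounds persist up to length $n(\log n)^{\Omega(1)}$. We also determine the worst-case dependence on treewidth of the semantic read-once size of bounded-degree CNFs. Finally, for deterministic and randomized Boolean branching programs we prove the time–space tradeoff $T=\Omega(n\log(n/S)/\log\log(n/S))$. This squares the superlinear factor in the bound of Beame, Saks, Sun and Vee.

## 1. Introduction

A *nondeterministic branching program* (NBP) on $n$ Boolean variables is a directed acyclic graph with a source and a sink, some of whose edges are labelled by literals. It accepts an input if all labels on some source–sink path are true. Its *size* is its number of nodes. It has *length* at most $T$ if every accepted input has an accepting path with at most $T$ labelled edges. Length and logarithm of size model nonuniform nondeterministic time and space.

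A path is *consistent* if it contains no two opposite literals. An NBP is *syntactic read-$k$* if every source–sink path tests each variable at most $k$ times. It is *semantic read-$k$* if this is required only of consistent source–sink paths. A semantic read-$k$ program has length at most $kn$.

### Previous results

**Syntactic programs.** Exponential lower bounds are known for $k$ up to a small multiple of $\log n$ [BRS]. Razgon [R14] proved that CNFs of treewidth $\mathrm{tw}$ can require syntactic read-once NBPs of size $n^{\Omega(\mathrm{tw})}$, and asked about programs with repeated reads. His proof splices paths at a common node. This fails in the semantic model, because the spliced path may be inconsistent.

**Semantic and length-bounded nondeterministic programs.** Exponential lower bounds were known only for variables over larger domains [BJS, BSSV, J09]. The smallest domain reached, for read-once programs, was of size three, by Cook, Edmonds, Medabalimi and Pitassi [CEMP]. Over $\{0,1\}$, no superpolynomial bound was known even for semantic read-once programs. An exponential bound for that model is Research Problem 16.12 in Jukna's book [J12]; see also [R17].

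**Deterministic and randomized Boolean programs.** Ajtai [A] proved exponential lower bounds for deterministic programs of linear length. The best established tradeoff for programs of size $2^S$, due to Beame, Saks, Sun and Vee [BSSV], is
$$T=\Omega\Big(n\sqrt{\log(n/S)/\log\log(n/S)}\Big).$$
(The preprint arXiv:cs/0608085 claims a quadratic tradeoff. We follow the later literature, such as [GSV], which treats even $TS\ge n^{1+\varepsilon}$ as open.)

### New results

Logarithms are base 2. For integers $k\ge2$ put
$$\gamma_k=2^{-k^C},\qquad \gamma_k'=2^{-Ck^2\log^2k},$$
where $C$ is a sufficiently large absolute constant.

Let $n=\ell^3$ with $\ell$ even, and let $s=\ell^2$. Identify $\{0,1\}^n$ with $\mathbb F_{2^n}$ through any basis over $\mathbb F_2$. Define
$$\mathrm{NORM}_n(z)=1\iff z^{(2^n-1)/(2^s-1)}=1 .$$
With a standard polynomial basis, this function is in P.

**Theorem 1.** If $\gamma_k\ge n^{-1/3}$, every NBP of length at most $kn$ for $\mathrm{NORM}_n$ has size greater than $2^{\gamma_kn}$. If $\gamma'_k\ge n^{-1/3}$, every semantic read-$k$ NBP for it has size greater than $2^{\gamma'_kn}$.

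So semantic read-once NBPs, and all NBPs of linear length, need size $2^{\Omega(n)}$. For programs of size $2^S$, take the largest $k$ with $\gamma_k\ge(S/n)^{1/3}$. This gives $T=\Omega\big(n(\log(n/S))^{1/C}\big)$ whenever $n/S$ is sufficiently large.

Theorem 1 follows from a structural theorem. Write $n=2m$ and split an input as $z=(x,y)$ with $x,y\in\{0,1\}^m$. A *rectangle* is a set $\mathcal A\times\mathcal B$, with *sides* $\mathcal A,\mathcal B\subseteq\{0,1\}^m$.

**Theorem 2.** Let $P$ be an NBP on $n=2m$ variables. Suppose that either $P$ has length at most $kn$ and $\gamma=\gamma_k$, or $P$ is semantic read-$k$ and $\gamma=\gamma_k'$. Assume $\gamma n\ge\log n$. If $P$ has size at most $2^{\gamma n}$ and accepts at least $2^{(1-\gamma)n}$ inputs, then it accepts every input in some rectangle whose sides both have size at least $2^{\gamma n}$.

The next theorem settles the semantic version of the problem studied in [R14], whose CNFs have bounded degree. Degree and treewidth refer to the primal graph.

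**Theorem 3.**

(a) A CNF with $n$ variables, maximum degree $d$ and treewidth $\mathrm{tw}$ has a semantic read-once NBP of size $O(2^{O(d\cdot\mathrm{tw})}n^2)$.

(b) For every $k$ there is an explicit infinite family of bounded-degree CNFs for which every NBP of length at most $kn$ has size $2^{\Omega(n)}$.

Part (a) is a short combination of known ideas. Part (b) shows that, for a suitable constant degree, it cannot be improved to $2^{o(\mathrm{tw})}\mathrm{poly}(n)$.

Finally, let $\mathrm{Ext}:\{0,1\}^m\times\{0,1\}^m\to\{0,1\}$ be the polynomial-time two-source extractor of [CZ]. A randomized program is a distribution over deterministic programs that obey the given length and size bounds.

**Theorem 4.** Let $k$ be a sufficiently large integer and let $1\le S\le k^{-50k}n$. A deterministic branching program of length at most $kn$ and size at most $2^S$ agrees with $\mathrm{Ext}$ on at most a $1/2+4/k$ fraction of inputs. Hence, when $n/S$ is sufficiently large, randomized programs of size $2^S$ computing $\mathrm{Ext}$ with error $1/3$ have length
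$$T=\Omega\Big(\frac{n\log(n/S)}{\log\log(n/S)}\Big).$$

### Method and credit

As in [BRS, BJS], we cut computations into segments. This gives a dense set of accepted inputs that is a conjunction of narrow DNFs. The difficulty is that the set of variables read by a segment can itself encode the input. Fixing such sets by pigeonhole costs more than the one bit that a Boolean variable supplies.

Instead, we reveal the *first* true term of each DNF, in small random batches. Before each batch we find a scale of random restriction at which the remaining bits are nearly independent. At that scale, the batch destroys at most half of a suitable measure of uncertainty. The outcome is a subcube that contains many accepted points and on which almost all the DNFs are identically true (Section 3). We then pair this subcube with a much larger block of variables from the other half of the input (Section 4).

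Decoding a first true term is the idea of Razborov's proof of the switching lemma, in the form used by Lovett, Wu and Zhang [LWZ]. Identity (6) below is the area theorem for erasure channels [AKB], and our use of it is in the spirit of the pinning lemma [Mon, RT]. Random sets of segments are used in [BJS, A, BSSV], and variable sets of unequal size in [CEMP].

## 2. Preliminaries

We write $H$ for Shannon entropy, $h$ for binary entropy, and $\bar R=[m]\setminus R$. A *subcube* fixes some coordinates. Its *dimension* is the number of free coordinates.

If $B\subseteq[m]$ and $a_1,\dots,a_m\in[0,1]$ are jointly random and $\beta=\mathbb E|B|>0$, Jensen's inequality gives
$$\mathbb E\sum_{j\in B}h(a_j)\le\beta\, h\Big(\frac1\beta\,\mathbb E\sum_{j\in B}a_j\Big).\tag{1}$$
For $\delta\le1/2$, the number of partial assignments to at most $\delta a$ out of $a$ variables is at most
$$2^{(h(\delta)+\delta)a}\le2^{3\sqrt\delta\,a}.\tag{2}$$

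The hard functions come from two published results.

**Norm graphs [KRS].** Let $q$ be a prime power, let $\ell\ge2$, and let $\mathrm{Nm}(z)=z^{(q^\ell-1)/(q-1)}$ be the norm from $\mathbb F_{q^\ell}$ to $\mathbb F_q$. For distinct $x_1,\dots,x_\ell\in\mathbb F_{q^\ell}$, at most $\ell!$ elements $y$ satisfy $\mathrm{Nm}(x_i+y)=1$ for all $i$.

**Extractors [CZ].** There are a constant $c$ and a polynomial-time function $\mathrm{Ext}$ whose output bit is $m^{-\Omega(1)}$-close to uniform on any two independent $m$-bit sources of min-entropy at least $\log^cm$.

## 3. The subcube lemma

**Lemma 5.** For every integer $\kappa\ge2$ there is an integer $N\ge4$, with $N\le\kappa^{O(1)}$, such that the following holds. Let $r=2^N$ and $1\le\Delta\le2^{-N}m$. Let $G\subseteq\{0,1\}^m$ have size at least $2^{m-\Delta}$. Let $D_1,\dots,D_r$ be DNFs that are true on all of $G$ and whose terms have at most $\kappa m/r$ literals.

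Then there are a subcube $Q$, of some dimension $b$, and a set $J\subseteq[r]$ such that:

1. $2^{-N}m\le b\le m/(2N)$;
2. $|J|\le r/\big(3200\kappa(N+4)^2\big)$;
3. $D_i$ is true on all of $Q$ for every $i\notin J$;
4. $|G\cap Q|\ge2^{b/2}$.

Suppose in addition that, for every $y\in G$ and every choice of one term true at $y$ from each $D_i$, each variable occurs in at most $\kappa$ chosen terms. In this *bounded case* one can take $N=O(\kappa^2\log^2\kappa)$.

The rest of this section proves the lemma. We do not optimize constants.

### 3.1 Setup

For integers $t\ge0$ define
$$\tau_t=\frac{t^{1/600}}{20000\,\kappa}\quad\text{in general},\qquad \tau_t=\frac{t}{50\,\kappa}\quad\text{in the bounded case}.$$
Choose an integer $M\ge1$ such that, with $N=4000M^2$,
$$\tau_M\ge\ln\big(6400\kappa(N+4)^2\big).\tag{3}$$
The right side is $O(\log(\kappa M))$. So we can take $M=O((\kappa\log\kappa)^{600})$ in general, and $M=O(\kappa\log\kappa)$ in the bounded case.

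Order the terms of each $D_i$. Let $Y$ be uniform on $G$, and let $Z_i$ be the first term of $D_i$ that is true at $Y$. Let $d_j$ be the number of indices $i$ for which variable $j$ occurs in $Z_i$. Then $\sum_jd_j\le\kappa m$. In the bounded case, every $d_j\le\kappa$.

Give each $i\in[r]$ an exponential clock of rate 1, independently of each other and of $Y$. Let $K_t$ be the set of indices whose clocks have rung by time $\tau_t$. The information revealed at stage $t$ is
$$W_t=\big(K_t,(Z_i)_{i\in K_t}\big).$$

For a set $R\subseteq[m]$ and $j\in R$, put
$$p_t(j,R)=\Pr[Y_j=1\mid W_t,Y_{\bar R}].$$
Now let $R$ contain each coordinate with probability $\alpha\in(0,1]$, independently of each other and of everything else. Put $u(p)=2\min(p,1-p)$ and define
$$
\begin{aligned}
f_t(\alpha)&=\frac1{\alpha m}\,\mathbb E\sum_{j\in R}h(p_t(j,R))=\frac1m\sum_{j=1}^m\mathbb E\,h\big(p_t(j,R\cup\{j\})\big),\\
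v_t(\alpha)&=\frac1{\alpha m}\,\mathbb E\sum_{j\in R}u(p_t(j,R))=\frac1m\sum_{j=1}^m\mathbb E\,u\big(p_t(j,R\cup\{j\})\big),\\
g_t(\alpha)&=\frac1{\alpha m}\,H(Y\mid W_t,R,Y_{\bar R}).
\end{aligned}
$$

Since $u$ is concave, forgetting information can only increase the expected value of $u$ at a conditional probability. Hence
$$v_t(\alpha)\text{ is nondecreasing in }\alpha,\qquad v_t(\alpha)\le1.\tag{4}$$
Subadditivity of entropy, Jensen's inequality and the identity $h(p)=h(u(p)/2)$ give
$$0\le g_t\le f_t\le h(v_t/2).\tag{5}$$

For a fixed set $R$, let $\phi(R)=H(Y\mid W_t,Y_{\bar R})$. By the chain rule,
$$\phi(R\cup\{j\})-\phi(R\setminus\{j\})=H\big(Y_j\mid W_t,Y_{\overline{R\cup\{j\}}}\big).$$
The derivative in $\alpha$ of the polynomial $\mathbb E\phi(R)=\alpha mg_t(\alpha)$ is the sum over $j$ of the expectations of these differences. That sum is $mf_t(\alpha)$. Therefore
$$\alpha\, g_t'(\alpha)=f_t(\alpha)-g_t(\alpha).\tag{6}$$

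Call $\alpha$ *flat at stage $t$* if $f_t(\alpha)-g_t(\alpha)\le v_t(\alpha)/100$.

### 3.2 A flat scale gives a nearly uniform subcube

Fix $t$ and $\alpha$. Write $V=(W_t,R,Y_{\bar R})$ and $p_j=p_t(j,R)$. Given $(Y,V)$, use fresh independent coins to put each $j\in R$ into a set $B$ with probability
$$\frac{\min(p_j,1-p_j)}{p_j}\ \text{ if }Y_j=1,\qquad \frac{\min(p_j,1-p_j)}{1-p_j}\ \text{ if }Y_j=0 .$$
The denominator used is almost surely nonzero. Let $Q$ be the subcube through $Y$ with free coordinates $B$, and let $\beta=\mathbb E|B|$.

**Claim 6.** We have $\beta=\alpha m\,v_t(\alpha)$, and $B$ contains no variable of any $Z_i$ with $i\in K_t$. If $\alpha$ is flat at stage $t$, then $H(Y\mid V,Q)\ge0.99\beta$.

*Proof.* For $j\in R$ we have $\Pr[j\in B\mid V]=u(p_j)$, which gives the value of $\beta$. If $j\in R$ occurs in a revealed term, then $W_t$ determines $Y_j$, so $u(p_j)=0$.

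Fix a value of $V$. Let $\nu$ be the conditional law of $Y$, and let $\pi$ be the product of its marginals. Their relative entropy is
$$\mathrm{KL}(\nu\|\pi)=\sum_{j\in R}h(p_j)-H(\nu).$$
Suppose we apply the same sampling rule to a point drawn from $\pi$. For each $j\in R$, the events "$j\in B$ and $Y_j=0$" and "$j\in B$ and $Y_j=1$" are then equally likely. The coordinates are independent, so given $Q$ this point is uniform on $Q$.

By the chain rule for relative entropy, $\mathrm{KL}(\nu\|\pi)$ is therefore at least the expected relative entropy of $\nu(\cdot\mid Q)$ with respect to the uniform law on $Q$. Averaging over $V$ gives
$$\beta-H(Y\mid V,Q)\le\alpha m\big(f_t(\alpha)-g_t(\alpha)\big)\le\beta/100.\qquad\square$$

### 3.3 Revealing one batch

**Claim 7.** If $\alpha$ is flat at stage $t$ and $v_t(\alpha)\ge2^{-t-1}$, then $v_{t+1}(\alpha)\ge v_t(\alpha)/2$.

*Proof.* Take $V,B,Q,\beta$ as above, so that $\beta\ge\alpha m2^{-t-1}$. Let $U$ be the set of $j\in B$ that occur in some $Z_i$ with $i\in K_{t+1}\setminus K_t$.

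Given $K_t$, the set $K_{t+1}$ is independent of $(Y,V,Q)$. Each remaining index joins it with probability at most $\theta=\tau_{t+1}-\tau_t$.

*Step 1: $\mathbb E|U|\le\beta/50$.* In the bounded case, $\mathbb E|U|\le\kappa\theta\beta=\beta/50$.

In general, $j\in B$ requires that $j\in R$ and that none of the $d_j$ terms containing $j$ was revealed by stage $t$. Given $Y$, this has probability $\alpha e^{-\tau_td_j}$. So for any threshold $d>0$,
$$\mathbb E|U|\le d\theta\beta+\alpha\sum_j\mathbb E\big[\mathbf 1_{d_j>d}\;e^{-\tau_td_j}\big].$$

- For $t=0$, take $d=200\kappa$. Then $d\theta=1/100$. Since $\sum_jd_j\le\kappa m$, the second term is at most $\alpha m/200\le\beta/100$.
- For $t\ge1$, take $d=6t/\tau_t$. Then $d\theta=6t\big((1+1/t)^{1/600}-1\big)\le1/100$. Since $e^6>400$, the second term is at most $\alpha me^{-6t}\le\beta/100$.

*Step 2: the new terms carry little information.* Let $Q'\subseteq Q$ be obtained by fixing the coordinates in $U$ to their values in $Y$. For $i\in K_{t+1}$, the term $Z_i$ is true on all of $Q'$. No earlier term of $D_i$ has this property, because earlier terms are false at $Y\in Q'$.

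Thus $Z_i$ is the first term of $D_i$ that is identically true on $Q'$. It follows that $(Q,K_{t+1},U,Y_U)$ determines $W_{t+1}$.

By subadditivity, (1) and Step 1, $H(U\mid B)\le\beta h(0.02)$. Also $H(Y_U\mid U)\le0.02\beta$. Hence, by Claim 6 and the conditional independence of $K_{t+1}$,
$$
\begin{aligned}
H(Y\mid V,Q,W_{t+1})&\ge H(Y\mid V,Q,K_{t+1})-H(U,Y_U\mid Q)\\
&\ge\big(0.99-h(0.02)-0.02\big)\beta\ \ge\ 0.82\,\beta .
\end{aligned}
$$

*Step 3: return to $v$.* Put $p'_j=\Pr[Y_j=1\mid V,Q,W_{t+1}]$. By subadditivity and (1),
$$0.82\,\beta\le\mathbb E\sum_{j\in B}h(p_j')\le\beta\,h\Big(\frac1{2\beta}\,\mathbb E\sum_{j\in B}u(p'_j)\Big).$$
Since $h(1/4)<0.82$, we get $\mathbb E\sum_{j\in B}u(p_j')\ge\beta/2$.

Extend the sum from $B$ to $R$. Then forget all conditioning except $(W_{t+1},R,Y_{\bar R})$. Neither operation decreases the expectation, so $\alpha m\,v_{t+1}(\alpha)\ge\beta/2$. $\square$

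The sets $R$ and $Q$ serve only to prove this inequality. They are not part of $W_{t+1}$, so we may change $\alpha$ between stages.

### 3.4 Finding flat scales

Put $L=100(M+4)$ and $\alpha_0=e^{-(2M+3)L}$. Since $\log(1/\alpha_0)\le3700M^2$,
$$2^{-N}\le2^{-M-3}\alpha_0.\tag{7}$$

**Claim 8.** Suppose $v_t(\alpha)\ge2^{-M-1}$ and $\alpha e^L\le1$. If no point of $[\alpha,\alpha e^L]$ is flat at stage $t$, then $v_t(\alpha e^L)\ge2v_t(\alpha)$.

*Proof.* Let $v'=v_t(\alpha e^L)$, so $v'\ge2^{-M-1}$ by (4). Integrate (6) with respect to $\ln\alpha$ over the interval. Using (4), (5) and $h(p)\le p\log(e/p)$, we get
$$(M+4)\,v_t(\alpha)=\frac L{100}\,v_t(\alpha)\le g_t(\alpha e^L)\le h(v'/2)\le(M+4)\frac{v'}2.\qquad\square$$

**Claim 9.** Some $\alpha\in[\alpha_0,e^{-L}]$ is flat at stage $M$ and has $v_M(\alpha)\ge2^{-M-1}$.

*Proof.* The variable $W_0$ is almost surely constant. Also $H(Y)\ge m-\Delta$ and $H(Y_{\bar R}\mid R)\le(1-\alpha_0)m$ at scale $\alpha_0$. By (7),
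$$g_0(\alpha_0)\ge1-\frac{\Delta}{\alpha_0m}\ge\frac{15}{16}.$$
So (5) gives $v_0(\alpha_0)\ge1/2$.

Start from $(t,\alpha)=(0,\alpha_0)$ and repeat the following.

- If $[\alpha,\alpha e^L]$ has no point that is flat at stage $t$, move to $(t,\alpha e^L)$.
- If it has such a point $\alpha'$ and $t<M$, move to $(t+1,\alpha')$.
- If it has such a point $\alpha'$ and $t=M$, stop and output $\alpha'$.

After $i$ moves of the first kind and $t$ of the second, the invariant is
$$v_t(\alpha)\ge2^{i-t-1},\qquad \alpha_0\le\alpha\le\alpha_0e^{(i+t)L}.$$
Whenever it holds, $v_t\le1$ forces $i+t\le2M+1$, so $\alpha e^L\le e^{-L}$. Claims 7 and 8, with (4), then show that the next move preserves it. The bound on $i+t$ also shows that the process stops. Its output has the required properties by (4). $\square$

### 3.5 Completing the proof of Lemma 5

Take $\alpha$ from Claim 9, and sample $B,Q$ at stage $M$ as in Section 3.2. Put $J=[r]\setminus K_M$ and $q=e^{-\tau_M}$. Conclusion 3 always holds, by Claim 6. By (7),
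$$\beta\ge\alpha m2^{-M-1}\ge4\cdot2^{-N}m .$$

Let $\Phi=\log|G\cap Q|-|B|/2$. Since $Y\in G\cap Q$, Claim 6 gives $\mathbb E\Phi\ge0.49\beta$. Also $\Phi\le|B|/2$ always. We bound the contributions of three bad events to $\mathbb E|B|$.

- The event $|B|<\beta/4$ contributes at most $\beta/4$.
- The event $|R|>m/(2N)$ contributes at most
$$\frac{2N}{m}\,\mathbb E|R|^2\le4N\alpha^2m\le4Ne^{-L}2^{M+1}\beta\le\beta/8 .$$
Here we used $\alpha m\ge1$.
- The event $|J|>2qr$ is independent of $R$, and has probability at most $e^{-qr/3}$ by Chernoff's bound. Since $q\ge e^{-M}$ and $r=2^{4000M^2}$, it contributes at most $\alpha me^{-qr/3}\le\beta/8$.

The union of these events therefore contributes at most $\beta/4$ to $\mathbb E\Phi$. So some outcome avoids all three and has $\Phi>0$. This outcome satisfies conclusions 1 and 4. It satisfies conclusion 2 by (3). $\blacksquare$

## 4. From subcubes to rectangles: proof of Theorem 2

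Put $\kappa=3k$ and take $N$ and $r=2^N$ from Lemma 5. Use the bounded case if $P$ is semantic read-$k$. For large enough $C$ we have $\gamma\le2^{-2N-4}$. With $S=\gamma n\ge\log n$, this gives
$$8rS\le2^{-N}m.\tag{8}$$
Let $w=\lceil kn/r\rceil$. Since $r\le m$, we have $w\le\kappa m/r$.

**Step 1: a dense conjunction of DNFs.** Each accepted input has an accepting path that can be cut into $r$ possibly empty segments, each with at most $w$ labels. Call the sequence of endpoints $(u_0,\dots,u_r)$ a *trace*. There are at most $2^{(r-1)S}$ traces.

Given a trace, let $D_i$ be the DNF whose terms are the label sets of the consistent paths from $u_{i-1}$ to $u_i$ with at most $w$ labels. Every input satisfying $D_1\wedge\dots\wedge D_r$ is accepted. Every accepted input satisfies this conjunction for some trace. Fix a trace whose satisfying set $F$ has size at least $2^{n-rS}$.

Choosing one true term from each $D_i$ at an input of $F$ gives a consistent source–sink path. So if $P$ is semantic read-$k$, each variable occurs in at most $k$ chosen terms, as the bounded case requires.

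**Step 2: one subcube serves many $x$.** Put $\Delta=rS+1$ and $F_x=\{y:(x,y)\in F\}$. Call a triple $(x,Q,J)$ *good* if $Q$ and $J$ satisfy conclusions 1–4 of Lemma 5 for the set $F_x$ and the restricted DNFs $D_i(x,\cdot)$.

For each $x$, fewer than $2^{m-\Delta}$ points of $F_x$ lie outside all subcubes of its good triples. Otherwise Lemma 5, applied to the set of those points, would give a good triple covering one of them. Hence
$$\sum_{(x,Q,J)\text{ good}}2^{\dim Q}\ge|F|-2^{n-\Delta}\ge2^{n-\Delta}.$$

So for some $b$ there are at least $2^{n-\Delta-b}/m$ good triples of dimension $b$. There are at most $\binom mb2^{m-b}2^r$ pairs $(Q,J)$ of that dimension. Since $b\ge2^{-N}m$, we have $\binom mb\le2^{(N+2)b}$, and (8) gives $\Delta+r+\log m\le b$.

Consequently we can fix $Q$ and $J$ such that $\mathcal X=\{x:(x,Q,J)\text{ is good}\}$ satisfies
$$|\mathcal X|\ge2^{m-(N+3)b}.$$

**Step 3: a larger block on the $x$ side.** Put
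$$a=(N+4)b\le m,\qquad \delta=\big(40(N+4)\big)^{-2}.$$
Fix $\lfloor m/a\rfloor\ge m/(2a)$ disjoint blocks of $x$-variables, each of size $a$.

For each $x\in\mathcal X$ and $y\in F_x\cap Q$, choose a term of $D_i$ true at $(x,y)$ for every $i\in J$. These terms together mention at most $|J|w\le\delta m/2$ variables. So in some block $A$, the set $U$ of mentioned variables has size at most $\delta a$. Give $(x,y)$ the *label* $(A,U,x_U)$.

By (2) and (8), the number of labels is at most
$$m\,2^{3\sqrt\delta a}\le2^{b/8+3b/40}\le2^{b/4}.$$
Each $x\in\mathcal X$ has $|F_x\cap Q|\ge2^{b/2}$. So it has a set $\mathcal B_x\subseteq F_x\cap Q$, of size at least $2^{b/4}$, on which the label is constant.

Classify each $x\in\mathcal X$ by this label $(A,U,x_U)$ together with $x_{\bar A}$. There are at most $2^{b/4+m-a}$ classes. Some class $\mathcal A$ therefore has size at least
$$2^{m-(N+3)b-(b/4+m-a)}=2^{3b/4}.$$
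Choose $x^*\in\mathcal A$ and put $\mathcal B=\mathcal B_{x^*}$.

Let $x\in\mathcal A$ and $y\in\mathcal B$.

- If $i\notin J$, then $D_i(x,y)$ is true, because $(x,Q,J)$ is good and $y\in Q$.
- If $i\in J$, the term chosen at $(x^*,y)$ mentions no variable of $A\setminus U$. The strings $x$ and $x^*$ differ only on $A\setminus U$, so that term is true at $(x,y)$.

Thus $\mathcal A\times\mathcal B\subseteq F$. By (8), both sides have size at least $2^{b/4}\ge2^S$. $\blacksquare$

## 5. Explicit functions

### Proof of Theorem 1

Let $\gamma$ be $\gamma_k$ or $\gamma_k'$, as appropriate. Then $\gamma n\ge n^{2/3}=s\ge\log n$. The function accepts $(2^n-1)/(2^s-1)\ge2^{n-s}$ inputs.

If it had a program of size at most $2^{\gamma n}$, Theorem 2 would give an accepted rectangle with both sides of size at least $2^s=2^{\ell^2}>\ell!$. In the field, $(x,y)=(x,0)+(0,y)$. So this rectangle contradicts the norm graph theorem with $q=2^s$. $\blacksquare$

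### Proof of Theorem 3(a)

Razgon [R22] shows that such a CNF is the conjunction of two CNFs of primal pathwidth $O(d\cdot\mathrm{tw})$. Each of these has a layered ordered decision diagram of width $2^{O(d\cdot\mathrm{tw})}$ that reads all variables, in its own order. We combine them using the ones-then-zeros device known from the semantic program for exact perfect matching (see [J12]).

Simulate the first diagram on guessed bits, testing a variable only when its guess is 1. Then simulate the second on guessed bits, testing a variable only when its guess is 0. Keep a count of the tests, up to $n$. Accept if both diagrams accept and exactly $n$ tests were made.

On a consistent source–sink path, the two tested sets are disjoint and have total size $n$. So every variable is tested exactly once, and both guessed strings equal the input. Conversely, correct guesses accept every satisfying input. The counter multiplies the size by $O(n)$. $\blacksquare$

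### Proof of Theorem 3(b)

Put $\gamma=\gamma_{2k}$. Take a constant $\rho$ and an explicit infinite family of $\rho$-regular bipartite graphs with $p$ vertices per side, in which any two sets of at least $\gamma p$ vertices on opposite sides are joined by an edge. Powers of any explicit constant-degree expander family give such graphs, by the expander mixing lemma.

Fix an integer $\ell\ge\rho/\gamma$. Split each of $x$ and $y$ into $p$ blocks, $x^1,\dots,x^p$ and $y^1,\dots,y^p$, viewed as elements of $\mathbb F_{2^{\ell^3}}$. Put $m=p\ell^3$.

For each edge $ij$, add $\ell^2$ Boolean variables encoding an element $\sigma_{ij}\in\mathbb F_{2^{\ell^2}}$, and impose the constraint
$$\mathrm{Nm}(x^i+y^j)=\sigma_{ij}.$$
Each constraint has constantly many variables, and each variable is in at most $\rho$ constraints. So the constraints form a bounded-degree CNF. It has $\rho p\ell^2\le\gamma m$ added variables.

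Suppose it has an NBP of size at most $2^{2\gamma m}$ whose length is at most $k$ times the number of variables. Every $(x,y)$ satisfies the CNF for exactly one $\sigma$. Fix a $\sigma$ with at least $2^{2m-\gamma m}$ solutions. The restricted program has $2m$ variables and length at most $2k\cdot2m$. For large $p$, Theorem 2 gives a rectangle $\mathcal A\times\mathcal B$ of solutions with sides of size at least $2^{2\gamma m}$.

At least $\gamma p$ of the block projections of $\mathcal A$ have size at least $2^{\gamma\ell^3}$. Otherwise $|\mathcal A|<2^{\gamma p\ell^3}\cdot2^{p\gamma\ell^3}=2^{2\gamma m}$. The same holds for $\mathcal B$.

So some edge $ij$ joins two projections of size at least $2^{\gamma\ell^3}\ge2^{\ell^2}>\ell!$. On their product, $\mathrm{Nm}(x^i+y^j)$ is the constant $\sigma_{ij}$. If $\sigma_{ij}=0$, both projections must be singletons, which is impossible. Otherwise, dividing both by an element of norm $\sigma_{ij}$ contradicts the norm graph theorem. $\blacksquare$

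## 6. Deterministic and randomized programs: proof of Theorem 4

In a deterministic program, every non-sink node queries a variable and has one successor for each answer. The sinks are labelled 0 or 1. Here Lemma 5 is not needed, and the unequal blocks of Section 4 give a better bound.

Set
$$q=k^{-6},\qquad r=k^{25k},\qquad \delta=2k^{-4},\qquad b=\lfloor k^{-24k}m/4\rfloor,$$
$$\lambda=\lceil\log(8e\,k^{24k})\rceil,\qquad a=(\lambda+1)b,\qquad w=\lceil kn/r\rceil .$$
We have $n\ge k^{50k}$ and $\lambda=O(k\log k)$. So for large $k$,
$$w\le\frac{3km}r,\quad a\le m,\quad \binom mb\le2^{\lambda b},\quad \max\big(rS,\ 3\sqrt\delta\,a,\ \sqrt n\big)\le\frac b4.\tag{9}$$

Cut each computation into $r$ consecutive segments of $w$ queries, where segments are cut short once a sink is reached. The *trace* lists the endpoints of the segments. There are at most $2^{rS}$ traces, and the trace determines the output.

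Choose $J\subseteq[r]$ by including each index independently with probability $q$. Independently, choose a uniformly random set $A$ of $a$ of the $x$-variables. For an input $z$, define:

- $\mathrm{core}(z)$, the set of $y$-variables queried by no segment outside $J$;
- $U(z)$, the set of variables of $A$ queried by segments in $J$.

Call $z$ *regular* if $|\mathrm{core}(z)|\ge b$ and $|U(z)|\le\delta a$.

**Most inputs are regular.** Fix $z$. At least $m/2$ of the $y$-variables are queried at most $4k$ times. Let $\xi$ count those that lie in the core. Then $\mu=\mathbb E\xi\ge q^{4k}m/2\ge2b$.

Two of the indicators in $\xi$ are independent unless their variables share a segment. Hence $\mathrm{Var}\,\xi\le4kw\mu$, and Chebyshev's inequality gives
$$\Pr[\xi<b]\le\frac{16kw}{\mu}\le96k^{2-k}\le\frac1k .$$
Also $\mathbb E|U(z)|\le q\cdot2km\cdot a/m=\delta a/k$, so $\Pr[|U(z)|>\delta a]\le1/k$. Fix $J$ and $A$ for which at most a $2/k$ fraction of inputs are irregular.

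**Partition into rectangles.** For regular $z$, let $B(z)$ consist of the first $b$ variables of its core. The *type* of $z$ consists of its trace, the sets $B=B(z)$ and $U=U(z)$, and the values of $z$ outside $(A\setminus U)\cup B$.

Suppose $z=(x,y)$ and $z'=(x',y')$ have the same type. The input $(x,y')$ differs from $z$ only on $B$, and from $z'$ only on $A\setminus U$. By induction along the trace, its segments outside $J$ run as on $z$, and its segments in $J$ run as on $z'$. So it is regular and has the same type. Each type class is therefore a rectangle on which the output is constant.

**Most inputs lie in large rectangles.** First count the pairs $(x,\text{type})$ that occur. Given $x$ and a trace, run the segments outside $J$ from the starting nodes listed in the trace. This defines a decision tree on $y$, whose leaves are disjoint subcubes. If $(x,y)$ has this trace, the free coordinates of its leaf are exactly its core.

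Split each leaf of dimension at least $b$ into subcubes whose free coordinates are the first $b$ free coordinates of the leaf. These subcubes are disjoint, so there are at most $2^{m-b}$ possibilities for $(B,y_{\bar B})$. By (2) and (9), there are at most $2^{b/4}$ possibilities for $(U,x_U)$. The number of pairs $(x,\text{type})$ is thus at most
$$2^m\cdot2^{rS}\cdot2^{m-b}\cdot2^{b/4}\le2^{n-b/2}.$$

A pair $(y,\text{type})$ is determined by $y$, the trace, $B$, $(U,x_U)$ and $x_{\bar A}$. So the number of these pairs is at most
$$2^m\cdot2^{rS}\cdot2^{\lambda b}\cdot2^{b/4}\cdot2^{m-a}\le2^{n-b/2}.$$

It follows that the rectangles with a side smaller than $2^{b/4}$ contain at most $2\cdot2^{n-b/4}\le2^n/k$ inputs in total.

Thus all but a $3/k$ fraction of the inputs are partitioned into rectangles with constant output and with both sides of size at least $2^{\sqrt n}$. On each such rectangle, the program agrees with $\mathrm{Ext}$ on at most a $1/2+m^{-\Omega(1)}\le1/2+1/k$ fraction of inputs. This proves the first assertion.

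A randomized program with error $1/3$ has in its support a deterministic program with agreement at least $2/3$. Take the largest integer $k$ with $k^{50k}\le n/S$. Then $T>kn$, and $k=\Omega(\log(n/S)/\log\log(n/S))$. $\blacksquare$
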